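\documentclass[10pt]{article}
\usepackage{amsmath, amsfonts, amsthm, amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand \R {\mathbb R}
\newcommand \be {\begin{equation}}
\newcommand \ee {\end{equation}}
\newcommand \del \partial
\newcommand \eps \varepsilon
\newcommand \la \langle
\newcommand \ra \rangle
\newcommand \Zcal {{\mathcal Z}}
\newcommand \Ccal {{\mathcal C}}
\newcommand \Rcal {{\mathcal R}}
\newcommand \Pcal {{\mathcal P}}
\newcommand \Ecal {{\mathcal E}}
\newcommand \Vcal {{\mathcal V}}
\newcommand \Dcal {{\mathcal D}}
\newcommand \Hb {{\mathbf H}}
\newcommand \bb {{\mathbf b}}
\newcommand \rb {{\mathbf r}}
\newcommand \Ob {{\overline\Omega}}
\DeclareMathOperator{\dv}{div}
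\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}
\newcommand \step[1] {\medskip\noindent{\sl #1}}

\begin{document}

\title{Curvature Blow-up or Symmetry at Vacuum Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the maximal development of arbitrary smooth vacuum initial data in dimension $3+1$, and any portion of its singular boundary which lies at finite proper time and is determined by a compact part of the data. We prove that either the curvature, measured in parallel frames, blows up in the region causally related to this portion, or else the spacetime has a local Killing field. No foliation, smallness, non-collapsing or inextendibility is assumed. The result applies inside black holes as well as to the singularities given by Hawking's theorem. We first show that a boundary with bounded curvature is ruled by null geodesics, and deduce that the cosmological time is of class $C^{1,1}$ and almost concave. A sharp inequality for the Bel--Robinson energy then forces the metric to be flat or boost invariant near the singularity.
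\end{abstract}


\section{Introduction}

\subsection*{Aims of this paper}

The theorems of Penrose and Hawking show that large classes of solutions to the Einstein equations contain incomplete geodesics. They do not show that anything becomes large. Whether the curvature must blow up, apart from exceptional solutions, is a question that goes back to Hawking and Ellis \cite[Chapter 8]{HE}. It also lies behind the work of Chen and LeFloch \cite{CL}, who measured curvature in the frames that an observer transports along geodesics and, with singularities in view, asked what geometry a bound on this quantity allows.

Bounded curvature is compatible with incompleteness. The standard examples are the compact quotients of the Milne and flat Kasner spacetimes, which are flat, and the Taub spacetime, which has a Killing field acting as a boost near its horizon. Our objective is to prove that flatness and boost symmetry are the only obstructions to blow-up, for every vacuum singularity that is determined by a compact part of the initial data (Theorem~\ref{main} below).

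Two difficulties should be pointed out. First, the examples above collapse, so no bound on the injectivity radius is available. We work instead in the tangent space of an observer, where the exponential map is a local isometry defined on a domain with a rough boundary. Second, we assume no foliation and no extension of the spacetime, and only a bound on the curvature itself. The time function, the horizons and the control of higher derivatives must all be obtained from the maximality of the development.


\subsection*{Earlier work}

Blow-up of the curvature is known in several symmetry classes, for instance by the work of Ringstr\"om \cite{Ring1,Ring2}. It is also known in perturbative regimes: near stable big bang solutions \cite{FRS}, and near the Kerr Cauchy horizon \cite{Gurriaran,LS}.

For general spacetimes, Clarke \cite{Clarke1,Clarke2} and R\'acz \cite{Racz1,Racz2} showed that suitable bounds on the curvature, together with an algebraic genericity condition, allow one to extend a globally hyperbolic spacetime. Such results give blow-up only if the spacetime is already known to be inextendible. For example, the main theorem of \cite{Racz2} assumes a form of strong cosmic censorship, and concludes that the curvature or one of its first derivatives blows up. The observation that large boosts force the limiting Weyl tensor to be of type D is due to Clarke \cite{Clarke1}, and we use it in Section~\ref{sec-axis}.

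The breakdown criteria of Anderson \cite{Anderson} and of Klainerman and Rodnianski \cite{KR} continue a foliation with constant mean curvature as long as certain quantities stay bounded; see also \cite{CL2} for local foliations. These criteria do not address what happens when the mean curvature tends to infinity.

Moncrief and Isenberg \cite{MI} discovered that compact Cauchy horizons carry Killing fields. For smooth metrics and non-degenerate horizons, see \cite{FRW,PR,Petersen}; for bifurcate horizons, see \cite{FRW,AIK}. In these works the horizon is given in advance, as a hypersurface up to which the metric is smooth. A singularity with bounded curvature need not admit any extension \cite{CR}.

Finally, Mess \cite{Mess}, Bonsante \cite{Bonsante} and Barbot \cite{Barbot} described flat maximal spacetimes in terms of convex domains supported by null planes, and of the cosmological time \cite{AGH}. Sections~\ref{sec-gen} and \ref{sec-time} establish a curved version of that picture.


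\subsection*{Outline of this paper}

In Section~\ref{sec-pre} we define curvature singularities and construct charts near the other boundary points. In Section~\ref{sec-gen} we prove that a null geodesic of the boundary issues from each of those points. In Section~\ref{sec-time} we study the cosmological time. Section~\ref{sec-axis} shows that either the metric is flat or the boundary carries a parallel timelike plane, and Section~\ref{sec-kill} constructs a Killing field in the second case. Section~\ref{sec-final} deals with generic data.

We state the results for singularities in the past. Given a point $x$, set
$$
\Zcal(x) := \overline{I^+(I^-(x))}.
$$
The set $I^-(x)$ cuts out a portion of the singular boundary, and $\Zcal(x)$ is the region causally related to that portion. With time reversed, $\Zcal(x)$ is the closure of all that the observers passing through $x$ can see before their time runs out. A {\sl curvature singularity} is an ideal point near which the curvature is unbounded in parallel frames, in the sense of Hawking and Ellis; see Definition~\ref{def-sing}.

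\begin{theorem}[Curvature blow-up or symmetry]
\label{main}
Let $(M,g)$ be the maximal globally hyperbolic development of smooth vacuum initial data on a $3$-manifold $\Sigma$. Let $x\in M$ be such that
\begin{itemize}
\item[(A1)] $\Zcal(x)\cap\Sigma$ is compact,
\item[(A2)] no timelike geodesic contained in $\Zcal(x)$ is past complete.
\end{itemize}
Then at least one of the following holds.
\begin{itemize}
\item[(i)] A past incomplete causal geodesic contained in $\Zcal(x)$ ends at a curvature singularity.
\item[(ii)] The region $I^-(x')$ is flat for some $x'\in I^-(x)$.
\item[(iii)] A non-empty open subset of $I^-(x)$ carries a spacelike Killing field, which acts as a boost at the singularity (Theorem~\ref{boost}).
\end{itemize}
\end{theorem}

If $\Sigma$ is closed and has positive mean curvature then, by Hawking's theorem, (A1)--(A2) hold at {\sl every} point $x$. After reversing time, they also hold at every point inside a Schwarzschild black hole. The theorem is local on the singular boundary: in the absence of local Killing fields, every portion of it satisfying (A1)--(A2), however small, is causally related to a curvature singularity.

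\begin{corollary}[Generic initial data]
\label{generic}
Let $\Dcal$ be the space of smooth vacuum data on a closed manifold, with the $C^\infty$ topology, or a space of smooth asymptotically flat vacuum data, with its weighted $C^\infty$ topology. Let $\Dcal_0\subset\Dcal$ be the open set of data whose development has no global Killing field. Outside a meagre subset of $\Dcal_0$, alternative (i) holds at every point $x$ that satisfies (A1)--(A2).
\end{corollary}


\section{Preliminaries on Lorentzian geometry}
\label{sec-pre}

\subsection*{Basic definitions}

Throughout, $(M,g)$ is as in Theorem~\ref{main} and has signature $(-,+,+,+)$. We use the following standard facts.
\begin{itemize}
\item[(F1)] If $K,K'$ are compact, so is $J^+(K)\cap J^-(K')$. A past or future inextendible causal curve leaves every compact set. Causally related points are joined by a longest causal geodesic, and each point is joined to $\Sigma$ by a longest one, normal to $\Sigma$ \cite{HE}.
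\item[(F2)] A compact, acausal, spacelike submanifold with boundary is contained in a spacelike Cauchy hypersurface \cite[Theorem 1.1]{BS}.
\item[(F3)] $M$ is the maximal development of each of its spacelike Cauchy hypersurfaces $S$. Every globally hyperbolic vacuum development of an open subset of $S$ embeds isometrically in $M$, by a map extending the identity. This is the usual localized form of the Choquet-Bruhat--Geroch theorem \cite{CBG,Sbierski}.
\end{itemize}
We denote the curvature tensor by $W$. It equals the Weyl tensor, has zero divergence, and satisfies
\be
\label{wave}
\Box\nabla^jW=\sum_{a+b=j}\nabla^aW*\nabla^bW, \qquad j\ge0,
\ee
where $*$ stands for contractions with constant coefficients.


\subsection*{Reference metric}

Let $\pi:F\to M$ be the bundle of time-oriented orthonormal frames $(e_0,\dots,e_3)$, with structure group $G$, solder form $\theta$ and connection form $\omega$. Components of tensors are functions on $F$. We write $\la\cdot,\cdot\ra$ for the Minkowski product and $|\cdot|$ for the Euclidean norm of components. This norm depends only on $T=e_0$: it is the norm $|\cdot|_T$ of the reference metric $g_T=g+2\,T\otimes T$ used in \cite{CL}. The future unit timelike vectors of $\R^{1,3}$ form the hyperbolic space $\Hb$, and $|X|_S\le e^{\dist(S,S')}|X|_{S'}$ for $S,S'\in\Hb$ and any vector $X$.

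Following Schmidt \cite{Schmidt}, we give $F$ the Riemannian metric $|\theta|^2+|\omega|^2$ and denote its completion by $\widehat F$. Points of $\widehat F\setminus F$ are called {\sl ideal}. Each element of $G$ acts on $F$ by a bi-Lipschitz map, and so acts on $\widehat F$. A parallel frame along an incomplete geodesic has finite length, and converges to an ideal point, the {\sl endpoint} of the geodesic.

\begin{definition}
\label{def-sing}
An ideal point is a {\rm curvature singularity} if $|W|$ is unbounded in each of its neighborhoods.
\end{definition}

This property is invariant under $G$. By joining a rapidly converging sequence of frames at which $|W|\to\infty$, one obtains a curve in $M$ with finite generalized affine length along which the curvature is unbounded in a parallel frame. This is a p.p.\ curvature singularity in the terminology of \cite{HE}.

Let $\Phi(u,v)$ be the frame obtained by transporting $u$ for unit time along the geodesic whose initial velocity has components $v$. For a Lipschitz family $\Phi(u(\sigma),s\,v(\sigma))$, the quantities $J=\theta(\del_\sigma)$ and $N=\omega(\del_\sigma)$ satisfy the Jacobi equations
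\be
\label{jacobi}
\del_sJ=Nv+\del_\sigma v,\qquad \del_sN=W(v,J).
\ee


\subsection*{Exponential map}

Fix a small universal constant $\eps>0$. Let $u$ be a frame at $p$ and let $\delta>0$. Multiply $g$ by $\delta^{-2}$ and use $u$ to identify $T_pM$ with $\R^{1,3}$. Let $\Omega$ be the set of past timelike vectors $y$, with $|y|<200$, for which $\exp_py$ is defined. As in \cite[Section 7]{CL}, we use the {\sl radial frame} $\Phi(u,y)$. We say that $(u,\delta)$ defines a {\sl chart} if $|W|\le\eps$ in all radial frames.

The {\sl center} of the chart is $o=(-100,0,0,0)$, and $B_r$ is the Euclidean ball of radius $r$ about $o$. We take $\del\Omega$ and $\Ob$ inside $B_{10}$, and consider only charts in which $\del\Omega$ meets $B_{1/2}$. In a chart, components refer to the radial frame, and constants are universal unless otherwise stated.

\begin{lemma}[Geometry of a chart]
\label{chart}
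\begin{itemize}
\item[(a)] One has $|\theta-dy|+|\omega|\le C\eps$ on $\Omega$, and $\theta,\omega$ extend continuously to $\Ob$. In particular, $g$ pulls back to a Lorentzian metric on $\Omega$ that is continuous on $\Ob$.
\item[(b)] If $y_j\in\Omega$ tends to $\del\Omega$, then $\exp_py_j$ leaves every compact set. A future causal curve starting in $\Omega$ cannot reach $\del\Omega$. In $B_{10}$, the set $\Omega$ is the region above the graph of a $2$-Lipschitz function.
\item[(c)] Let $y\in\Ob\cap B_5$ and let $v$ be future causal with $|v|\le4$. The geodesic with data $(y,v)$ is defined for unit time and ends at a point $E(y,v)\in\Ob$, which lies in $\Omega$ if $y\in\Omega$ or if $v$ is timelike. The differential of $E(y,v)-y-v$ is $O(\eps)$. The transported frame differs from the radial one by a matrix $I+O(\eps)$ whose differential is $O(\eps)$.
\item[(d)] The map $\iota(y,L)=\Phi(u,y)L$ extends to $(\Ob\cap B_5)\times G$, and is locally a bi-Lipschitz homeomorphism onto an open subset of $\widehat F$.
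\end{itemize}
\end{lemma}

\begin{proof}
The inequality in (a) follows from \eqref{jacobi} along radial geodesics. Suppose that $y_j\to y\in B_{10}$ and that $\exp_py_j$ stays in a compact set $K$. The radial geodesics to $y_j$ lie in $J^+(K)\cap J^-(p)$, and so does the limit geodesic. By (F1), $y\in\Omega$. This proves the first claim in (b). The second follows, since a future causal curve from $y$ projects into $J^+(\exp_py)\cap J^-(p)$. Hence $\Omega\cap B_{10}$ is stable under translations within $B_{10}$ by vectors $(v^0,v')$ with $v^0\ge2|v'|$, which gives the graph. A radial segment ending on $\del\Omega$ therefore lies in $\Omega$ except for its endpoint, and the continuity in (a) follows from \eqref{jacobi} by dominated convergence.

Two nearby points $y,y'\in\Ob$ can be joined through $\Omega$ by going up, across and down. We call such a path, of length at most $7|y-y'|$, a {\sl tent}. Thus functions with bounded differential on $\Omega$ extend to $\Ob$.

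For $y\in\Omega$, (c) follows from (b) and \eqref{jacobi}, and it extends to $\Ob$ by continuity. If $y\in\del\Omega$ and $v$ is timelike, then for small $s>0$ the point $E(y,sv)$ is joined to a point just above $y$ by a timelike segment. It is therefore in $\Omega$.

By (a), $\iota$ is locally Lipschitz, and by (b) short curves of $F$ can be lifted through $\iota$. Suppose that two points of $\Omega\times G$ close to $(y,L)$ have the same image. Flow both for a fixed time in a fixed future timelike direction. The results have the same image and lie near a point of $\Omega\times G$, where $\iota$ is injective. So they coincide, and so do the initial points. Together with the lifting of short curves, this proves (d).
\end{proof}

An ideal point is called {\sl regular} if it equals $\iota(b,L)$ in some chart, with $b\in\del\Omega\cap B_{1/2}$. The union $\overline F$ of $F$ and the regular points is open in $\widehat F$ and locally compact, and $W$ is bounded near each of its points. For small future causal $v$, the flow $\Phi(\cdot,v)$ extends to a locally Lipschitz map on $\overline F$.

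A Lipschitz curve $u(\sigma)$ in $\overline F$ has a velocity $(\theta,\omega)$ almost everywhere, by (a) and (d). It is the weak limit of the velocities of the curves $\Phi(u(\sigma),se_0)$ as $s\to0$. So it does not depend on the chart, and \eqref{jacobi} holds down to $s=0$.

If $\xi$ is regular and $\delta$ is small, then $(\Phi(\xi,100\delta e_0),\delta)$ defines a chart with $\iota(o,I)=\xi$. We call it a chart {\sl centered} at $\xi$. The scale $\delta$ can be chosen uniformly on compact sets of regular points.

\begin{lemma}[Endpoints with bounded curvature]
\label{room}
If the endpoint $\xi$ of a past incomplete causal geodesic is not a curvature singularity, then it is regular.
\end{lemma}

\begin{proof}
Let $u(s)$, $s<a$, be the parallel frame, with $\theta(\del_s)=-v$ and $v$ future causal. Set $w(s,\sigma)=\Phi(u(s),\sigma e_0)$. While these frames are defined and close to $\xi$, \eqref{jacobi} gives $\theta(\del_sw)=-v+O(\sigma^2)$. Choose $s_0$ close to $a$ and $\sigma_0>0$ small, and solve $\sigma'=-C_1\sigma^2$ with $\sigma(s_0)=\sigma_0$. For $C_1$ large, the curve $\pi w(s,\sigma(s))$ is past causal. For $s_0\le s\le s_1<a$ and $0\le\sigma\le\sigma(s)$, the points $\pi w(s,\sigma)$ thus remain in the compact set $J^+(\pi u(s_1))\cap J^-(\pi w(s_0,\sigma_0))$. By (F1) and continuity in $s_1$, they are all defined.

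Since $\sigma(a)>0$, there is a fixed $\delta>0$ such that $(w(s,100\delta),\delta)$ defines a chart for all $s$ close to $a$. Its center carries the frame $u(s)$. If $a-s$ is much smaller than $\delta$, the rest of the geodesic lifts to $B_{1/2}$ and ends on $\del\Omega$.
\end{proof}


\section{Null generators of the boundary}
\label{sec-gen}

Consider a chart. For $n\in S^2$, let $\lambda_n$ be the radial geodesic through $o+(0,n)$, parametrized by future proper time so that $\lambda_n(0)\in\del\Omega$. Let $D$ be the part of $\Ob\cap B_5$ enclosed by these lines. The set $D\cap\del\Omega$ is compact.

Project $E(y,v)$ from the origin to the hyperplane $y^0=-100$, for $y\in D$ and $v$ future null. By Lemma~\ref{chart}(c), as a function of the spatial part of $v$, this is a translation up to an error with Lipschitz constant less than $1/4$. So there is a unique null or zero vector $v$, Lipschitz in $(y,n)$, with $E(y,v)\in\lambda_n$. Define the {\sl arrival time} $\varphi_n$ by
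$$
E(y,v)=\lambda_n(\varphi_n(y)).
$$
It is continuous in $(y,n)$, non-negative on $D$, and positive on $D\cap\Omega$. By the Gauss lemma, $\ell_n:=-\nabla\varphi_n$ equals $v$ divided by $|\la v,\lambda_n'\ra|$, the product being taken at the end of the segment. So $\ell_n$ is future null and, by Lemma~\ref{chart}(c),
\be
\label{hess}
|\nabla^2\varphi_n|\le C \quad\text{at a fixed distance from the lines } \lambda_n.
\ee
In particular $\varphi_n$ is $C^1$ up to $\del\Omega$ there. If $X$ is future causal, then $d\varphi_n(X)\ge0$, with equality only when $X$ is parallel to $\ell_n$. We say that $n$ is {\sl active} at $b\in\del\Omega$ if $\varphi_n(b)=0$.

For a regular point $\xi$, let $\Gamma(\xi)$ be the cone of future null (or zero) vectors $v$ such that $\Phi(\xi,sv)$ is ideal for all small $s>0$. In a chart we write $\Gamma(b)$ for $\Gamma(\iota(b,I))$.

\begin{theorem}[Existence of generators]
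\label{gen}
At every $b\in\del\Omega\cap B_{1/2}$ some $n$ is active, and $\Gamma(b)$ consists of the non-negative multiples of the vectors $\ell_n(b)$ with $n$ active.
\end{theorem}

\begin{proof}
Suppose that $\varphi_n(b)>0$ for all $n$. In Steps~1--4 we contradict the maximality of $M$.

\step{Step 1. A spacelike support.}
As $\kappa\to\infty$, the function $h=-\kappa^{-1}\log\int_{S^2}e^{-\kappa\varphi_n}\,dn$ converges uniformly to $\min_n\varphi_n$ on $D\cap\del\Omega$. This minimum is positive at $b$ and vanishes on the lines $\lambda_n$. So, for large $\kappa$, the maximum of $h$ on $D\cap\del\Omega$ is attained at a point $b_1$ off these lines. The vector $-\nabla h(b_1)$ is a positive average of null vectors that are not all parallel, hence is future timelike.

Set $\zeta=dh(b_1)$, so that $\zeta(y-b_1)\le o(|y-b_1|)$ on $\del\Omega$. For small $\eta$ and then small $r$, the function $\zeta(y-b_1)-\eta|y-b_1|^2/r$ is negative on $\del\Omega\cap\{|y-b_1|=r\}$. It has therefore a local maximum on $\del\Omega$ at a point $b_2$ with $|b_2-b_1|<r$. Subtract $\eta|y-b_2|^2/r$ and a constant. We obtain a quadratic polynomial $\psi$ and a closed ball $B$ about $b_2$ such that $\psi(b_2)=0$, the vector $-\nabla\psi$ is future timelike on $B\cap\Ob$, and
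\be
\label{support}
\big(\{\psi\ge0\}\cap B\big)\setminus\{b_2\}\subset\Omega.
\ee

\step{Step 2. Smoothness up to $\psi=0$.}
Let $\chi$ be a cut-off function supported in $B$ and equal to $1$ near $b_2$. By \eqref{support}, the set $\{\psi\ge0\}\cap\mathrm{supp}\,d\chi$ is compact in $\Omega$, so all commutators with $\chi$ are bounded. The slices $\{\psi=c\}$ are uniformly spacelike and the radial frame has bounded connection. Hence the standard energy inequality for \eqref{wave}, and the Sobolev inequalities on the slices, hold with constants independent of $c>0$.

We claim that $\chi\nabla^jW$ and its covariant derivative are bounded in $L^2$ on the slices as $c\to0$. Assume this for smaller values of $j$. In \eqref{wave}, the terms with $a,b<j$ are bounded in $L^2$ since $H^1\subset L^4$. The remaining terms are $O(|\nabla^jW|)$ since $W$ is bounded. Gronwall's inequality proves the claim. The embeddings $H^1\subset L^6$ and $W^{1,6}\subset L^\infty$, applied to the functions $|\nabla^jW|$, then show that each $\nabla^jW$ is bounded on $\{\psi>0\}\cap B$.

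The radial segments that end in $\{\psi>0\}$ near $b_2$ lie in the union of $\{\psi>0\}\cap B$ and a compact subset of $\Omega$. If $\theta,\omega$ have $m-1$ bounded derivatives in $y$ on these segments, then the components of $W$ have $m$, and \eqref{jacobi} gives $m$ bounded derivatives for $\theta,\omega$. So all derivatives of the metric are bounded on $\{\psi>0\}$ near $b_2$.

\step{Step 3. The map $\exp_p$ is injective near $b_2$.}
Let $\xi=\iota(b_2,I)$. We first claim that if $u_j\to\xi$ and $u_jL_j\to\xi$ in $\overline F$, then $L_j\in G$ is bounded. Otherwise there are future null vectors $v_j$ of a fixed small length with $L_jv_j\to0$ along a subsequence, and
$$
\Phi(u_jL_j,v_j)=\Phi(u_j,L_jv_j)\,L_j.
$$
By \eqref{support}, the left-hand side stays over a compact subset of $M$. By Lemma~\ref{chart}(b), the right-hand side does not. This proves the claim.

In particular the stabilizer of $\xi$ is compact, so it fixes a small future timelike vector $v$. It then fixes the frame $\Phi(\xi,v)\in F$, and so is trivial. Now let $y_j,y_j'\in\Omega$ tend to $b_2$ and have the same image in $M$. Then $\iota(y_j',I)=\iota(y_j,L_j)$ for some $L_j$. By what precedes $L_j\to I$, and Lemma~\ref{chart}(d) gives $y_j=y_j'$ for large $j$. We shrink $B$ so that $\exp_p$ is injective on $B\cap\Omega$.

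\step{Step 4. Extension.}
Let $D_c$ be the part of $\{\psi=c\}$ lying over a closed spatial ball of small radius $r$ about $b_2$. If $r$ is small, then $\exp_pD_c$ is acausal for all small $c>0$. Indeed, lift a future causal curve joining two of its points, starting from $D_c$. If the lift stays in $B$, it ends on $D_c$ by Step~3; this is impossible since $\psi$ increases along it. Otherwise the lift meets the compact set $Z=\{\psi\ge0\}\cap\del B\subset\Omega$. The curve then ends in the compact set $J^+(\exp_pZ)\cap J^-(p)$, which is disjoint from $\exp_pD_c$ for small $r$ and $c$ by Lemma~\ref{chart}(b).

By (F2) and (F3), every development of the interior of $D_c$ embeds in $M$. By Step~2, the data on $D_c$ are uniformly smooth as $c\to0$. The local existence theorem therefore continues the radial geodesic through $b_2$ to the past of $D_c$, for a time independent of $c$. But its remaining length is $O(c)$. This contradiction shows that some $n$ is active at $b$.

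\step{Step 5. Description of $\Gamma(b)$.}
If $n$ is active, the null segment from $b$ to $\lambda_n$ ends on $\del\Omega$, so it lies in $\del\Omega$ by Lemma~\ref{chart}(b). Thus $\ell_n(b)\in\Gamma(b)$. Conversely, let $v\in\Gamma(b)$ and let $n$ be active at $E(b,sv)$, with $s>0$ small. Along the segment, $\varphi_n$ is non-negative, non-decreasing, and vanishes at the end. So it vanishes identically, $n$ is active at $b$, and $v$ is parallel to $\ell_n(b)$.
\end{proof}

\begin{corollary}
\label{cons}
\begin{itemize}
\item[(a)] The cones $\Gamma(\xi)$ and their convex hulls have closed graphs over the set of regular points.
\item[(b)] Along a Lipschitz curve $u(\sigma)$ of regular points, $\theta(\dot u)$ is orthogonal to $\Gamma(u(\sigma))$ for almost every $\sigma$.
\item[(c)] If a past incomplete causal geodesic has a regular endpoint, so do all causal geodesics with nearby initial frame and velocity. Their affine length and their endpoint depend continuously on these data.
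\end{itemize}
\end{corollary}

\begin{proof}
Part (a) follows from the continuity of $\varphi_n$ and $\ell_n$. For (b), an active $\varphi_n$ has a minimum along the curve, so $d\varphi_n(\dot u)=0$. For (c), the future velocity $v$ at the endpoint is not in $\Gamma$, because the geodesic lies in $M$. So $d\varphi_n(v)>0$ for an active $n$. A nearby geodesic follows the given one until close to the endpoint, and then lifts to the chart. There $\varphi_n$ is small and decreases at a definite rate, so the geodesic reaches $\del\Omega$ after a short time.
\end{proof}


\section{Cosmological time}
\label{sec-time}

Let $\tau(y)$ be the supremum of the lengths of past causal curves from $y$. For a regular point $\xi$, set
$$
P(\xi):=\Hb\cap\conv\Gamma(\xi).
$$
This is the convex hull in $\Hb$ of the points at infinity given by $\Gamma(\xi)$. We call $\xi$ {\sl critical} if $e_0\in P(\xi)$, and then call $\gamma_\xi(t)=\pi\Phi(\xi,te_0)$, $t>0$, its {\sl ray}. The frame $\xi L$ is critical exactly when $Le_0\in P(\xi)$.

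\begin{proposition}[Longest geodesics]
\label{rays}
\begin{itemize}
\item[(a)] A timelike geodesic which has a regular endpoint, and is a longest past curve from one of its points, is a ray.
\item[(b)] If $\xi$ is critical, then for small $t$, locally uniformly in $\xi$, the segment $\gamma_\xi((0,t])$ is the unique longest past curve from $\gamma_\xi(t)$.
\end{itemize}
\end{proposition}

\begin{proof}
We use a centered chart, in which the geodesic is $o+t\del_0$.

(a) If $e_0\notin\conv\Gamma(o)$, there is a vector $X$ with $\la X,e_0\ra>0$ and $d\varphi_n(X)>0$ for all $n$ active at $o$. We claim that $o+sX\in\Omega$ for small $s>0$. Otherwise, along a sequence $s\to0$, there are points $y_s=o+sX+\mu_s\del_0\in\del\Omega$ with $0\le\mu_s\le Cs$. Let $n_s$ be active at $y_s$. A limit $n$ of the $n_s$ is active at $o$, and
$$
0\ge\varphi_{n_s}(y_s)-\varphi_{n_s}(o)=d\varphi_n(sX+\mu_s\del_0)+o(s),
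$$
which is impossible. For a small fixed $\kappa>0$, the segment from $o+\kappa tX$ to $o+t\del_0$ thus lies in $\Omega$. Its length is $t\,\big(1+\kappa\la X,e_0\ra+O(\kappa^2)\big)+o(t)>t$. So the geodesic is not a longest curve.

(b) Write $e_0=\sum c_i\ell_{n_i}(o)$ with $c_i\ge0$ and $n_i$ active, and set $\varphi=\sum c_i\varphi_{n_i}$. Then $\varphi\ge0$, $\varphi(o)=0$, $-\nabla\varphi(o)=e_0$ and $|\nabla^2\varphi|\le C$. Since $\varphi(\gamma_\xi(t))\le2t$ and $\nabla\varphi$ is uniformly timelike near $o$, every past causal curve from $\gamma_\xi(t)$ has Euclidean length $O(t)$ in the chart. By Corollary~\ref{cons}(c) there is a longest one, of length $t'\ge t$. Let $b'$ be its endpoint and $T'$ its future unit tangent there. Then $t'|T'|\le Ct$, so $|T'|\le C$. By (a), there is a function $\varphi'$ with the same properties as $\varphi$ relative to $(b',T')$.

Let $\Delta$ be the integral of $\theta$ along a tent from $o$ to $b'$, so that $\Delta=b'-o+O(\eps|b'-o|)$. Taylor's formula along the tent, with $\varphi(b')\ge0$ and $\varphi'(o)\ge0$, gives
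\be
\label{two}
\la e_0,\Delta\ra\le C|\Delta|^2,\qquad -\la T',\Delta\ra\le C|\Delta|^2.
\ee
Set $Y=te_0-t'T'$, so that $|Y|\le Ct$. From $E(o,te_0)=E(b',t'T')$ and Lemma~\ref{chart}(c) we get $\Delta=Y+O(\eps|Y|)$. As $\la e_0,Y\ra\ge t'-t$, the first inequality in \eqref{two} gives $t'-t\le C(\eps+t)|Y|$. Hence $|Y|\le Ct\,|e_0-T'|$. Adding the two inequalities in \eqref{two}, we find
$$
C^{-1}t\,|e_0-T'|^2\le(t+t')\big(-\la e_0,T'\ra-1\big)=\la e_0-T',Y\ra\le C(\eps+t)\,t\,|e_0-T'|^2.
$$
For small $\eps$ and $t$, this forces $T'=e_0$ and $Y=\Delta=0$.
\end{proof}

{\sl From now until the end of Section~\ref{sec-kill}, we assume (A1)--(A2), and that alternative (i) of Theorem~\ref{main} fails.} By Lemma~\ref{room}, every past incomplete causal geodesic in $\Zcal=\Zcal(x)$ then has a regular endpoint. Replacing $x$ by an earlier point, we assume that $x\in I^-(\Sigma)$. Note that $\Zcal$ is closed and that $J^+(\Zcal)\subset\Zcal$. Constants may now depend on $M$ and $x$.

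\begin{proposition}[Compactness of the set of rays]
\label{compact}
Every past inextendible causal geodesic in $\Zcal$ is incomplete. The set $\Ccal$ of critical frames whose ray lies in $\Zcal$ is compact.
\end{proposition}

\begin{proof}
{\sl Step 1. Normal geodesics.} Consider past-directed geodesic segments in $\Zcal$, issuing normally from $\Sigma$, with lengths $a_j$ and parallel frames adapted to $\Sigma$ initially. By (A1), we may assume that the initial frames converge. Let $a\le\infty$ be the length of the limit geodesic. If $\liminf a_j<a$, the final frames subconverge in $F$. Otherwise the limit geodesic lies in $\Zcal$, so $a<\infty$ by (A2), and the final frames converge in $\overline F$ by Corollary~\ref{cons}(c). Thus all such segments have bounded length, and $|W|$ is bounded along them. In particular, the Lorentzian distance $\rho$ to $\Sigma$ is bounded on $\Zcal\cap J^-(\Sigma)$.

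\step{Step 2. Causal geodesics.}
Let $\eta$ be a past causal geodesic in $\Zcal\cap\{\rho\ge\rho_0\}$, with $\rho_0>0$. Given a point $y$ on $\eta$, let $T$ be the tangent of a longest segment from $y$ to $\Sigma$. Let $y_1$ be the point of this segment at a fixed small distance from $y$. The sum $\widetilde\rho$ of $\rho(y_1)$ and the local distance to $y_1$ is smooth near $y$ and touches $\rho$ from below there. By Step~1 and \eqref{jacobi}, $|\nabla^2\widetilde\rho|_T\le C$ at $y$. Along $\eta$, we have at $y$
$$
\widetilde\rho\,'=|\la\eta',T\ra|\ge|\eta'|_T/\sqrt2,\qquad \widetilde\rho\,''\ge-2C\,(\widetilde\rho\,')^2.
$$
So $e^{2C\rho}$ is convex along $\eta$. Being increasing and bounded, it is defined on a bounded interval only.

\step{Step 3. Rays.}
Let $\Vcal$ be the set of pairs $(u,v)$, where $u$ is an adapted frame on $\Zcal\cap\Sigma$, $v$ is causal with $v^0=-1$, and the past inextendible geodesic with these data lies in $\Zcal$. This set is compact. By Step~2 and Corollary~\ref{cons}(c), the endpoint $\xi(u,v)$ is regular and continuous on $\Vcal$. By Corollary~\ref{cons}(a), the condition $-v\in\conv\Gamma(\xi(u,v))$ defines a compact subset $\Vcal'$. No $v$ in $\Vcal'$ is null: otherwise $-v$ would belong to $\Gamma$, whereas the geodesic lies in $M$. Every ray crosses $\Sigma$, so $\Ccal$ is the set of frames $\xi(u,v)L$ with $(u,v)\in\Vcal'$ and $Le_0$ parallel to $v$. Hence it is compact.
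\end{proof}

Fix $K$ and $\delta_0>0$ such that $|W|\le K$ within distance $\delta_0$ of $\Ccal$. Fix a small $t_1<\delta_0/3$ such that Proposition~\ref{rays}(b) holds on $\Ccal$ for $t\le3t_1$.

Let $\Ccal_x\subset\Ccal$ be the set of critical frames whose ray lies initially in $I^-(x)$. It is open among critical frames. If $\xi\in\Ccal_x$ and $\xi L$ is critical, then $\xi L\in\Ccal_x$, since $\gamma_{\xi L}(t')\in I^-(\gamma_\xi(t))$ when $t'$ is much smaller than $t$. Set
$$
M_1:=\{\gamma_\xi(t)\,:\,\xi\in\Ccal_x,\ 0<t<2t_1\}.
$$

\begin{proposition}[Regularity of the cosmological time]
\label{time}
The set $M_1$ is open and contains $I^-(x)\cap\{\tau<2t_1\}$. On $M_1$, the function $\tau$ is locally $C^{1,1}$ and the rays are the integral curves of $T=-\nabla\tau$. Almost everywhere, $k=\nabla T$ satisfies on $T^\perp$
\be
\label{kbound}
-C\le k\le\frac1\tau+C,\qquad \tr k\ge\frac1\tau-C.
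\ee
\end{proposition}

\begin{proof}
Let $y\in I^-(x)$. By Proposition~\ref{compact} and Corollary~\ref{cons}(c), the length of past causal geodesics from $y$ is a continuous function on the compact set of directions. So there is a longest one, and it is a ray from $\Ccal_x$. The same argument applies to $y$ near a point $\gamma_\xi(t)\in M_1$. In that case, by uniqueness, the longest geodesic is close to $\gamma_\xi$. This proves the first sentence.

At $\gamma_\xi(t)$, the function $\tau$ is touched from below by $t_0$ plus the local distance from $\gamma_\xi(t_0)$, for any $t_0<t$. It is touched from above by $3t_1$ minus the local distance to $\gamma_\xi(3t_1)$. By \eqref{jacobi}, the second fundamental forms of the level sets of these functions are $(t-t_0)^{-1}+O(1)$ and $O(1)$. So $\tau$ is locally semi-convex and semi-concave, hence $C^{1,1}$. Letting $t_0\to0$, we obtain the first two bounds in \eqref{kbound}.

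Since $P(\xi)$ is the hull of points at infinity, $e_0$ is interior to a segment of $P(\xi)$. The corresponding family of rays has a Jacobi field with $J=te+O(t^3)$ and $\del_tJ=e+O(t^2)$, where $|e|=1$. As $kJ=\del_tJ$ wherever $T$ is differentiable, $k$ has an eigenvalue at least $1/t-C$. The last bound follows.
\end{proof}

We identify the space of rays of $\Ccal_x$ with the $C^{1,1}$ hypersurface $\Rcal=M_1\cap\{\tau=t_1\}$. It is achronal and relatively compact in $M$, so it has finite volume. Along a Lipschitz path in $\Rcal$, choose Lipschitz frames with $e_0=T$ and transport them back to $t=0$. By \eqref{jacobi}, this gives a Lipschitz curve in $\Ccal_x$.


\section{Flatness or a parallel axis}
\label{sec-axis}

Let $w$ be a locally Lipschitz tensor field on $M_1$ with the algebraic symmetries of a Weyl tensor. Let $\mathsf E,\mathsf B$ be its electric and magnetic parts relative to $T$, and normalize $|w|^2=|\mathsf E|^2+|\mathsf B|^2$. Contracting the Bel--Robinson tensor of $w$ three times with $T$ gives a future causal vector field $\Pcal[w]$ with $d\tau(\Pcal[w])=|w|^2$ and
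$$
\dv\Pcal[w]=-3\tr(\mathsf Sk)+O(|w|\,|\dv w|),\qquad \mathsf S=|w|^2\,\mathrm{Id}-2\mathsf E^2-2\mathsf B^2;
$$
see \cite[Chapter 7]{CK}. Since $\mathsf E$ and $\mathsf B$ are trace-free, the eigenvalues of $\mathsf S$ lie in $[-|w|^2/3,|w|^2]$, and their sum is $|w|^2$. So $-3\tr(\mathsf S\Pi)\le|w|^2$ for every orthogonal projection $\Pi$, and hence whenever $0\le\Pi\le\mathrm{Id}$. By \eqref{kbound},
\be
\label{BR}
\dv\Pcal[w]\le\Big(\frac1\tau+C\Big)|w|^2+C\,|w|\,|\dv w|.
\ee
The coefficient of $1/\tau$ matches exactly the decay of volume given by \eqref{kbound}.

\begin{proposition}[The flat case]
\label{flat}
Suppose that $|W|_T\to0$ as $t\to0$ along each ray of $\Ccal_x$. Then $I^-(x')$ is flat for every $x'\in I^-(x)$ with $\tau(x')<t_1$.
\end{proposition}

\begin{proof}
Let $\Ecal(t)$ be the integral of $|W|^2$ over $I^-(x')\cap\{\tau=t\}$. The set $J^-(x')\cap\{s\le\tau\le t\}$ is a compact subset of $M_1$, because $\Ccal$ is compact. The flux of $\Pcal[W]$ through its null boundary is outgoing. So \eqref{BR} gives $\Ecal(t)/t\le C\,\Ecal(s)/s$ for $0<s<t$. By the last bound in \eqref{kbound}, the volume element at level $s$ is at most $Cs$ times that of $\Rcal$. Therefore
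$$
\frac{\Ecal(s)}s\le C\int_\Rcal|W|_T^2(\gamma(s))\,d\gamma,
$$
which tends to $0$ by dominated convergence.
\end{proof}

This is alternative (ii). {\sl We assume from now on that $W(\Phi(\xi_0,t_je_0))\to W_0\ne0$ for some $\xi_0\in\Ccal_x$ and some sequence $t_j\to0$.} By the choice of $\delta_0$,
\be
\label{good}
|W_0|_{Le_0}\le K\quad\text{whenever }\dist(\xi_0L,\Ccal)<\delta_0.
\ee

The set $P(\xi_0)$ contains a complete geodesic $\Lambda$ of $\Hb$, and \eqref{good} shows that $|W_0|_S$ is bounded for $S\in\Lambda$. The boosts along $\Lambda$ act diagonally on Weyl tensors, with weights $0,\pm1,\pm2$. So $W_0$ has weight zero: only its Newman--Penrose component $\Psi_2$ is non-zero. For such a tensor, $|W_0|_S^2$ is a positive multiple of $2+3\sinh^2(2\dist(S,\Lambda))$. Hence there is $R_0$ such that
\be
\label{tube}
|W_0|_S\le K\quad\Longrightarrow\quad\dist(S,\Lambda)\le R_0.
\ee
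It follows that $P(\xi_0)=\Lambda$. After a rotation of $\xi_0$, we may take $\Lambda=\Hb\cap\mathrm{span}(e_0,e_1)$.

A Lipschitz path in $\Rcal$ lifts to a curve $u$ in $\Ccal_x$. By Corollary~\ref{cons}(b), $\theta(\dot u)$ is orthogonal to $e_0$. We call $\int\la\theta(\dot u),\theta(\dot u)\ra^{1/2}$ the {\sl boundary length} of the path. It is at most $C$ times the length in $\Rcal$.

\begin{proposition}[Parallel axis]
\label{axis}
There is $d>0$ with the following property. Consider a Lipschitz path in $\Rcal$ starting at the ray of $\xi_0$, with boundary length less than $d$. Let $u(\sigma)$ be the horizontal curve in $\overline F$ which starts at $\xi_0$ and is obtained from a lift to $\Ccal_x$ by the action of $G$. Then $P(u(\sigma))=\Lambda$ for all $\sigma$.
\end{proposition}

\begin{proof}
Write $P_\sigma=P(u(\sigma))$. The tangent of the ray defines a continuous curve $T_\sigma\in P_\sigma$. Choose $R$ with $\sinh(R_0+2)\le\sin(1/100)\sinh R$, and set $d=\delta_0e^{-R-4}$. Fix $\sigma_1$, and call $S\in\Lambda$ {\sl admissible} if $\dist(S,P_\sigma)\le2$ for all $\sigma\le\sigma_1$.

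Let $S$ be admissible, let $\sigma\le\sigma_1$, and let $\ell$ be a point at infinity of $P_\sigma$. Let $S'$ be at distance $R$ from $S$ in the direction of $\ell$. By convexity, $S'$ is within distance $2$ of a point $S''=Le_0$ of $P_\sigma$. The frame $u(\sigma)L$ belongs to $\Ccal_x$. It is joined to $\xi_0L$ by the horizontal curve $uL$, of length $\int|\theta(\dot u)|_{S''}$. Now, for $\sigma'\le\sigma$, the vector $\theta(\dot u(\sigma'))$ is orthogonal to $P_{\sigma'}$, and $\dist(S'',P_{\sigma'})\le R+4$. So this length is less than $e^{R+4}d=\delta_0$. By \eqref{good} and \eqref{tube}, $\dist(S',\Lambda)\le R_0+2$.

Thus, seen from $S$, every point at infinity of $P_\sigma$ is within an angle $1/100$ of one of the two ends of $\Lambda$. Both ends occur, since $\dist(S,P_\sigma)\le2$. Consequently $\dist(S,P_\sigma)\le1$, and every point of $\Lambda$ within distance $1$ of $S$ is admissible.

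If one point of $\Lambda$ is admissible, all of them therefore are. A point at infinity that is not an end of $\Lambda$ is seen at a right angle from some point of $\Lambda$. So in that case $P_\sigma=\Lambda$ for all $\sigma\le\sigma_1$.

Finally, suppose that $\sigma_0=0$, or that $P_\sigma=\Lambda$ for $\sigma<\sigma_0$. Then $T_{\sigma_0}\in\Lambda$, and this point is admissible for $\sigma_1=\sigma_0$ and for $\sigma_1$ slightly larger. The result follows by continuity.
\end{proof}

Let $U\subset\Rcal$ be the open set of rays reached by the paths in Proposition~\ref{axis}. Over $U$, the set $P(\xi)$ is a line which is parallel along Lipschitz paths, and therefore depends on $\xi$ in a locally Lipschitz way. Boosting $\xi$ along this line gives a path of zero boundary length. So the boosts define a complete, locally Lipschitz flow on the double cover of $U$ on which the line is oriented.


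\section{Construction of the Killing field}
\label{sec-kill}

The following result gives alternative (iii), and completes the proof of Theorem~\ref{main}.

\begin{theorem}[Boost symmetry]
\label{boost}
An immersed neighborhood of an initial segment of $\gamma_{\xi_0}$ has locally bi-Lipschitz coordinates $(t,\alpha,z)$, with $t=\tau$, $\alpha\in\R$ and $z$ in a disc, in which $g$ is independent of $\alpha$. Up to a relative error $O(t^2)$,
$$
g=-dt^2+t^2(d\alpha+A)^2+|\vartheta|^2,
$$
where $A$ is a bounded one-form and $\vartheta$ a bounded coframe on the disc. The field $\del_\alpha$ is a smooth Killing field.
\end{theorem}

\begin{proof}
{\sl Step 1. Coordinates.} Let $\bb$ generate the boosts in the plane $(e_0,e_1)$, and $\rb$ the rotations in the plane $(e_2,e_3)$. The generator of the boost flow on $\Rcal$ is the value at $t_1$ of the Jacobi field with data $(0,e_1)$, so it is continuous and non-zero. Choose a small $C^1$ disc $\{|z|<2r\}$ in $U$, centered at the ray of $\xi_0$ and transverse to the flow. Over it choose a Lipschitz family $\xi(z)\in\Ccal_x$ with $P(\xi(z))=\Lambda$. Set
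$$
\Psi(t,\alpha,z):=\Phi\big(\xi(z)e^{\alpha\bb},\,te_0\big).
$$
The map $\pi\Psi$ is locally bi-Lipschitz, by transversality near $\alpha=0$ and by the flow property elsewhere. We pull back the geometry of $M$ by this map, and take components in the frame $\Psi$.

At $t=0$, Corollary~\ref{cons}(b) shows that $\theta$ takes values in $\mathrm{span}(e_2,e_3)$, and Proposition~\ref{axis} shows that $\omega$ takes values in $\mathrm{span}(\bb,\rb)$. Both spaces are fixed by $e^{\alpha\bb}$. Hence
\be
\label{init}
\theta=\vartheta,\qquad \omega=(d\alpha+A)\,\bb+A'\rb\qquad\text{at }t=0,
\ee
where $\vartheta,A,A'$ are bounded one-forms on the disc, {\sl independent of $\alpha$}. For $Z$ tangent to the disc, the Jacobi field of $Z-A(Z)\del_\alpha$ has data $(\vartheta(Z),0)$. Since $\pi\Psi$ is bi-Lipschitz near $(t,\alpha)=(t_1,0)$, it follows that $|\vartheta(Z)|\ge|Z|/C$.

By \eqref{jacobi}, on vectors tangent to the level sets of $t$,
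\be
\label{model}
\theta=\vartheta+t(d\alpha+A)\,e_1+O(t^2|\theta|),\qquad \omega=(d\alpha+A)\,\bb+A'\rb+O(t|\theta|).
\ee
So for $t\le t_2$, with $t_2$ small, $g_T$ is uniformly equivalent to $dt^2+t^2d\alpha^2+|dz|^2$. Moreover $k=t^{-1}e_1\otimes e_1+O(t)$, and we may assume that $|k|\le1.01/t$.

Let $W^\perp$ be the part of $W$ with non-zero boost weight. The frame $\Psi e^{\beta\bb}$ is within distance $Cte^{|\beta|}$ of $\Ccal$. Applying the bound $|W|\le K$ with $e^{|\beta|}$ of order $1/t$, for both signs of $\beta$, we obtain
\be
\label{perp}
|W^\perp|\le Ct.
\ee

\step{Step 2. Higher derivatives.}
We claim that
\be
\label{four}
|\nabla^4W|\le Ct^{-6}\qquad\text{for }|z|<r,\ t<t_2.
\ee
Fix $\alpha_0\in\R$ and $t_0\in(0,t_2)$; the constants in this step do not depend on them. Set
$$
s=t-t_0-\eta\,(|z|-r)_+,\qquad \mu=e^{-|\alpha-\alpha_0|}.
$$
Here $\eta>0$ is so small that $ds(X)\ge0.9\,dt(X)$ for all future causal $X$, and we take $t_2\le\eta r$. Integrals and norms are over $\{s>0,\ t<t_2\}$, for the measure $\mu\,d\mathrm{vol}$, whose mass is bounded. The frames $\Psi$ with $t_0\le t\le t_2$ lie in a compact subset of $F$, and those with $t=t_2$ in a fixed one. So all integrals below converge, and the boundary terms at $t=t_2$ are uniformly bounded.

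Fix a large integer $m$ and set, for $0\le a\le m$,
$$
f_a=s^{5a/4}\,|\nabla^aW|,\qquad X_a=1+\|f_a\|_{L^{2m/a}}.
$$
Note that $X_0\le C$. We first interpolate, as in \cite[Section 12]{Hamilton}. For $0<a<m$, write one factor in $|\nabla^aW|^{2m/a}$ as $\nabla(\nabla^{a-1}W)$ and integrate by parts. The derivatives of $\log s$, $\log\mu$ and $g_T$ are $O(1/s)$, so
$$
\int f_a^{2m/a}\le C+C\int f_{a-1}\,f_a^{2m/a-2}\,(f_a+f_{a+1}).
$$
H\"older's inequality gives $X_a^2\le CX_{a-1}(X_a+X_{a+1})$. The numbers $Y_a=\max_{b\le a}X_b$ thus satisfy $Y_a^2\le CY_{a-1}Y_{a+1}$, whence $Y_a\le CY_m^{a/m}$. Since $Y_m\le X_m+Y_{m-1}$, we conclude that
\be
\label{interp}
X_a\le CX_m^{a/m}.
\ee

Next, let $V=\nabla^{m-1}W$. Let $\Pcal$ be the energy current of the wave equation \eqref{wave} for $V$, with multiplier $T$, the indices of $V$ being contracted with $g_T$. It is future causal, with density $e=dt(\Pcal)=\frac12|\nabla V|^2$. We have $\nabla_Tg_T=0$, while $\nabla_Xg_T$ has operator norm $2|kX|$ on each of the $m+3$ indices of $V$. The term of $\dv\Pcal$ containing $\nabla g_T$ is therefore at most $2(m+3)|k|\,e$ in absolute value. Hence, with $C_0$ independent of $m$,
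$$
\dv\Pcal\ge-(2m+C_0)\,|k|\,e-C\,\Theta\,|\nabla V|,\qquad \Theta=\sum_{a+b=m-1}|\nabla^aW|\,|\nabla^bW|.
$$
Put $q=5m/2$. As $s\le t$, we obtain, with $C_0'$ independent of $m$,
$$
\dv(s^{q+1}\mu\Pcal)\ge\mu s^q\Big(\big(0.9\,q-2.02\,m-C_0'\big)\,e-Cs\,\Theta\,|\nabla V|\Big).
$$
For large $m$ the coefficient of $e$ exceeds $1$. Integrating, and using \eqref{interp},
$$
\int f_m^2\le C+C\int s^{q+2}\,\Theta^2\le C+CX_m^{2(m-1)/m}.
$$
So $X_m$ is bounded, and then all the $X_a$ are.

Take $m\ge25$ and let $t_0\to0$. On the cylinder $\{t<t_2,\ |\alpha-\alpha_0|<1,\ |z|<r\}$, the functions $f_4=t^5|\nabla^4W|$ and $f_5=t^{25/4}|\nabla^5W|$ are bounded in $L^{10}(t\,dt\,d\alpha\,dz)$. The coordinate gradient of $t^{12}|\nabla^4W|^2$ is at most $Ct^{3/4}f_4(f_4+f_5)$. This function is therefore bounded in $W^{1,5}(dt\,d\alpha\,dz)$, and Morrey's inequality gives \eqref{four}.

\step{Step 3. First derivatives.}
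Start from a point with $|z|<r/2$ and $t<t_2/2$, and follow a geodesic in one of the directions $e_0,\dots,e_3$ for a parameter length $l=t^{7/4}$. By \eqref{model}, the parallel frame differs from $\Psi$ by a bounded element of the stabilizer of $\Lambda$, up to an error $O(t)$. So, in the parallel frame, the components of non-zero weight of $W$ are $O(t)$ by \eqref{perp}. Their fourth derivatives are $O(t^{-6})$ by \eqref{four}. Their first derivatives are then $O(t/l+t^{-6}l^3)=O(t^{-3/4})$.

The Bianchi identity $\nabla^{AA'}\Psi_{ABCD}=0$ for the Weyl spinor expresses each covariant derivative of the component $\Psi_2$ through those of $\Psi_1$ and $\Psi_3$. Therefore
\be
\label{first}
|\nabla W|\le Ct^{-3/4}.
\ee
On $F$, the components of $W$ satisfy
\be
\label{dW}
dW+\omega\cdot W=(\nabla W)(\theta).
\ee
Evaluate this on $\del_\alpha$. We have $\theta(\del_\alpha)=O(t)$ and $\omega(\del_\alpha)=\bb+O(t^2)$, while $\bb\cdot W=O(t)$ by \eqref{perp}. Hence
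\be
\label{dalpha}
|\del_\alpha W|\le Ct^{1/4}.
\ee

\step{Step 4. Comparison with the boosted solution.}
Fix $a\in[-1,1]$. Let $\theta',\omega',W'$ be the pull-backs of $\theta,\omega,W$ by the translation $\alpha\mapsto\alpha+a$, and set $w=W'-W$. By \eqref{dalpha}, $w=O(t^{1/4})$.

By \eqref{init}, the two pairs of forms agree at $t=0$. They also agree on $\del_t$. On the other coordinate vectors, \eqref{jacobi} gives
$$
\del_t(\theta'-\theta)=(\omega'-\omega)\,e_0,\qquad \del_t(\omega'-\omega)=w(e_0,\theta)+W'(e_0,\theta'-\theta).
$$
By \eqref{model}, the norm of $\theta$ on such a vector, at any time before $t$, is at most $C$ times its norm at time $t$. So Gronwall's inequality gives, for the norms of $g_T$ and with the integral taken along the ray,
\be
\label{diff}
t^{-1}|\theta'-\theta|+|\omega'-\omega|\le C\int_0^t|w|.
\ee
The translate of \eqref{dW} reads
$$
dW'+\omega\cdot W'=(\nabla W)'(\theta)+(\nabla W)'(\theta'-\theta)-(\omega'-\omega)\cdot W'.
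$$
The first term on the right does not contribute to the divergence. By \eqref{first} and \eqref{diff}, we get $|\dv w|\le C\int_0^t|w|$.

Let $\zeta=(r/2-|z|-C_1t)_+\,e^{-\kappa|\alpha|}$. For $C_1$ large and $\kappa>0$ small, $d\zeta(\Pcal[w])\le\zeta|w|^2/(4t)$. Set
$$
\Ecal(t)=t^{-5/4}\int_{\{\tau=t\}}\zeta\,|w|^2.
$$
The volume element is comparable to $t\,d\alpha\,dz$. So $\Ecal(t)$ is comparable to $t^{-1/4}\int\zeta|w|^2\,d\alpha\,dz$, which is $O(t^{1/4})$. By \eqref{BR}, and since $\zeta$ is non-increasing in $t$,
$$
\Ecal'(t)\le C\,\Ecal(t)+Ct^{-1/4}\int\zeta\,|w|\Big(\int_0^t|w|\Big)\,d\alpha\,dz\le C\sup_{s\le t}\Ecal(s).
$$
As $\Ecal(0+)=0$, it follows that $\Ecal\equiv0$.

Thus $w=0$ on $\{\zeta>0\}$, and by \eqref{diff} the forms $\theta$ and $\omega$ are invariant under translations in $\alpha$ there. These translations are bi-Lipschitz maps which preserve the Lipschitz frame $\Psi$ and the connection. They are therefore isometries of class $C^{1,1}$, and so are smooth. They form a one-parameter group, whose generator $\del_\alpha$ is a Killing field, spacelike by \eqref{model}.
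\end{proof}


\section{Final remarks}
\label{sec-final}

\subsection*{Generic initial data}

Killing fields of a development correspond to Killing initial data (KIDs) on a Cauchy hypersurface. We use the following result of Beig, Chru\'sciel and Schoen \cite[Theorem 1.2 and Section 8]{BCS}. Suppose that smooth vacuum data have no non-zero KID on a compact domain, and let $y$ be an interior point. Then there are smooth vacuum perturbations, supported in the domain and arbitrarily small in any $C^k$ norm, which have no non-zero KID on any neighborhood of $y$. The same authors show that the absence of global KIDs is an open condition. They also show that it is dense, in H\"older topologies, among asymptotically flat data and among data with constant mean curvature on a closed manifold.

\begin{proof}[Proof of Corollary~\ref{generic}]
By Theorem~\ref{main}, it suffices to show that the data in $\Dcal_0$ whose development has a local Killing field form a meagre set. Let $b$ range over a countable basis of relatively compact balls of $\R\times\Sigma$. Let $O_b\subset\Dcal_0$ be the set of data for which the normal exponential map of $\Sigma$ is defined and is an immersion on $\overline b$. By Cauchy stability, $O_b$ is open, and the metric pulled back to $\overline b$ depends continuously on the data. So the subset $N_b\subset O_b$ on which this metric has a non-zero Killing field is relatively closed. By (F1), every open subset of a development contains the image of such a ball. It remains to show that $N_b$ has empty interior.

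Take data in $N_b$ and a point $y$ in the image of $b$. Using (F2), choose a spacelike Cauchy hypersurface $S$ through $y$ that coincides with $\Sigma$ outside a compact set. Since $S$ has no global KID, and KIDs form a finite-dimensional space, it has none on some large compact domain. Perturb the data on $S$ as above and evolve them back to $\Sigma$. By Cauchy stability, we obtain data arbitrarily close to the given ones, and equal to them outside a fixed compact set. For these data, $y$ still lies in the image of $b$. A non-zero Killing field on $b$ would induce a non-zero KID near $y$, so these data are not in $N_b$.
\end{proof}

\subsection*{Scope of the result}

Alternatives (ii) and (iii) cannot be omitted, as the Milne quotients and the Taub spacetime show. In alternative (i), the curvature is unbounded along a curve ending at the same ideal point as the geodesic. We do not claim that it is unbounded along the geodesic itself, nor that a scalar invariant blows up.

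Theorem~\ref{main} does not prove strong cosmic censorship. It allows a Cauchy horizon issuing from a locally naked curvature singularity. It also says nothing about a horizon issuing from infinity, such as that of the Kerr spacetime, where (A1) fails. Under (A1)--(A2) and in the absence of local Killing fields, it shows that a Cauchy horizon cannot form unless the curvature blows up.


\end{document}
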